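\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ch}{\C H}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\forms}{\mathcal{C}}
\newcommand{\w}{\omega}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Inverting the period map]{Theta Constants and the Inverse of the Period Map for Cubic Threefolds}
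\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of smooth cubic threefolds is known to be the complement of a divisor in an arithmetic quotient of the complex 10-ball. We write down the inverse of this isomorphism. We give 121 explicit theta series of weight one on the ball, prove that they are proportional to the third-order theta constants of the intermediate Jacobian, and recover every smooth cubic threefold from their values as a tangent cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The classical uniformization of plane cubics has two halves. Periods take a curve to a point of the upper half plane, and theta constants take that point back to an equation of the curve. Both halves are known for cubic surfaces. Their moduli space is a quotient of the 4-ball \cite{ACT02}, and the period map was inverted by Allcock and Freitag \cite{AF} and by Matsumoto and Terasoma \cite{MT}.

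For cubic threefolds the first half is due to Allcock, Carlson and Toledo \cite{ACT} and to Looijenga and Swierstra \cite{LS}. The primitive cohomology of the triple cover of $P^4$ branched over a smooth cubic $T$ is a Hermitian lattice $\Lambda$ of signature $(10,1)$ over $\E=\Z[\w]$, where $\w=e^{2\pi i/3}$. Its Hodge structure gives an isomorphism from the moduli space of smooth cubic threefolds to $P\Gamma\backslash(\ch^{10}-\HH)$. Here $\Gamma$ is the isometry group of $\Lambda$, and $\HH=\HH_\D\cup\HH_c$ is the union of the discriminant and chordal hyperplanes. The proofs get injectivity from Voisin's Torelli theorem and surjectivity from compactness, so they do not say which threefold belongs to a given point of the ball. The purpose of this paper is to supply the second half.

We need coordinates for $\Lambda$. On $\C^{11}$ put
\[
x\cdot y=-x_0y_0+x_1y_1+\dots+x_{10}y_{10},\qquad \ip xy=x\cdot\bar y .
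\]
Let $\theta=\w-\bar\w=\sqrt{-3}$, so that $\E/\theta\E=\F_3$. Let $C\subset\F_3^{11}$ be the 5-dimensional isotropic subspace of vectors
\[
(r,r,\ s,t,s+t,s-t,\ u,v,u+v,u-v,\ 0).
\]
Then $\Lambda$ is the lattice of vectors in $\E^{11}$ whose reduction modulo $\theta$ lies in $C$ (lemma~\ref{lem-lattice}), and $\ch^{10}$ is the set of lines spanned by vectors $z$ with $\ip zz<0$. For an integer $n$, let $\e(n)$ be $1$ if $n\equiv1,3$ mod $8$, let it be $-1$ if $n\equiv5,7$ mod $8$, and let it be $0$ if $n$ is even. For $n\in\Z^{11}$ put $\e(n)=\e(n_0)\cdots\e(n_{10})$. For $c\in C$ define
\begin{equation}\label{eq-series}
\vt_c(z)=\frac1{\sqrt{-z\cdot z}}
\sum_{\substack{n\in\Z^{11}\\ n\equiv c\bmod 3}}\e(n)
\exp\biggl(-\frac{\pi\sqrt3}{72}\Bigl(n\cdot n-2\,\frac{(n\cdot z)^2}{z\cdot z}\Bigr)\biggr).
\end{equation}
The square root is $z_0$ times the principal root of $1-\sum_{j\geq1}(z_j/z_0)^2$. Since $\vt_{-c}=-\vt_c$, the vector $\vt(z)\in\C^{243}$ lies in a fixed subspace of dimension 121. The following is contained in our main result, theorem~\ref{thm-main}.

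\begin{theorem}\label{thm-intro}
Let $z$ represent any point of $\ch^{10}-\HH$. Then $\vt(z)\neq0$. In $P^{242}$, with coordinates $X_c$ for $c\in C$, let $Z$ be the scheme defined by the cubics
\begin{equation}\label{eq-cubics}
\sum_{a\in C}X_aX_{a+b}X_{a-b}\qquad(b\in C)
\end{equation}
and the quadrics
\begin{equation}\label{eq-quadrics}
\sum_{b\in C}k_b\,X_{a+b}X_{a-b}\qquad(a\in C,\ k\in\ker M),
\end{equation}
where $M$ is the matrix with entries $M_{ab}=\vt_{a+b}(z)\,\vt_{a-b}(z)$. Then the projectivized tangent cone to $Z$ at $[\vt(z)]$ is a smooth cubic threefold, and it is the one with period point $z$.
\end{theorem}

Thus an equation for the threefold is obtained from the numbers $\vt_c(z)$ by linear algebra. We also show that $\vt$ maps the level $\theta$ cover of the moduli space injectively and immersively to $P^{120}$.

The theorem rests on an identity between two period maps. The series \eqref{eq-series} are theta constants of an abelian variety of dimension 11. The threefold also has an intermediate Jacobian $(J,\Theta)$ of dimension 5, whose periods are transcendental functions of $z$. Nevertheless the two have the same theta null point. More precisely, if $F$ is the cubic form and $\D$ the discriminant, then with the natural normalizations
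\begin{equation}\label{eq-identity-intro}
\bigl(\text{theta constants of }(J,3\Theta)\bigr)=\text{const}\cdot\D(F)^{1/24}\,\vt\bigl(z(F)\bigr).
\end{equation}

Section~\ref{sec-null} fixes our conventions on theta functions. In section~\ref{sec-recover} we show that an irreducible theta divisor can be recovered from its third-order null point. In section~\ref{sec-series} we identify \eqref{eq-series} as a null vector. In section~\ref{sec-nodal} we regard both sides of \eqref{eq-identity-intro}, divided by $\D^{1/24}$, as multivalued functions of $F$. They turn out to be locally bounded, to have the same monodromy, and to be homogeneous of the same small degree, $5/3$. In section~\ref{sec-cyclic} we prove that there is only one such function up to scale. The main theorem is deduced in section~\ref{sec-main}. Section~\ref{sec-hyperplanes} extends the inversion to $\HH_c-\HH_\D$. On $\HH_\D$ we have no pointwise formula, and the inverse is determined there only by continuity.

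The theorem of \cite{ACT,LS} has been refined in several ways. Kudla and Rapoport \cite{KR} interpreted the ball quotient as a moduli space of abelian 11-folds, which are the ones we use, and descended the period map to $\Q(\w)$. Zheng \cite{Zheng} treated the orbifold structure. The birational relation between the ball quotient and the locus of intermediate Jacobians is studied in \cite{CML,CMGHL}. We know of no earlier formula for the inverse, or for the intermediate Jacobian as a function on the ball.

The closest earlier work is \cite{MT}. It treats the 4-dimensional family of cyclic cubic threefolds by theta constants at $\theta$-torsion points, in the tradition of Picard and Shiga \cite{Shiga}. Our series are the rank 11 analogues of theirs, and their 80 theta constants reappear in section~\ref{sec-cyclic}. The matrix $M$ is a Moore matrix, as used by Gross and Popescu \cite{GP}. Section~\ref{sec-recover} follows the methods of Kempf \cite{Kempf}; quadrics of this kind for abelian surfaces were studied by Barth \cite{Barth}.

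\section{Theta null vectors}\label{sec-null}

This section collects standard material, in a form that covers both of our families of abelian varieties. A general reference is \cite[ch.~3, 6, 8]{BL}.

Let $V$ be a complex vector space with a positive-definite Hermitian form $H$, linear in its first argument. Let $N$ be a lattice on which $E=\im H$ is integral, and suppose that $K=N^\vee/N$ is isomorphic to $\F_3^{10}$, where $N^\vee$ is the dual under $E$. Let $\chi:N\to\{\pm1\}$ be a semicharacter, so $\chi(\lambda+\mu)=(-1)^{E(\lambda,\mu)}\chi(\lambda)\chi(\mu)$. The operators
\[
(t_\lambda f)(v)=e^{\pi H(v,\lambda)-\pi H(\lambda,\lambda)/2}f(v-\lambda)\qquad(\lambda\in V)
\]
satisfy $t_\lambda t_\mu=e^{-\pi iE(\lambda,\mu)}t_{\lambda+\mu}$. The theta functions for $(N,H,\chi)$ are the entire functions with $t_\lambda f=\chi(\lambda)f$ for all $\lambda\in N$. They are the sections of a symmetric ample line bundle $L$ on $V/N$, and form a space of dimension $243$.

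For $\lambda,\mu\in N^\vee$ put $U_\lambda=\chi(3\lambda)t_\lambda$ and $(\lambda,\mu)=3E(\lambda,\mu)\bmod 3$. The latter is a symplectic form on $K$. The operator $U_\lambda$ is unitary on $H^0(L)$, depends there only on the class of $\lambda$ in $K$, and satisfies
\[
U_\lambda U_\mu=\w^{(\lambda,\mu)}U_{\lambda+\mu}.
\]

A \emph{level structure} is a decomposition $K=C\oplus B$ into Lagrangian subspaces, the first of which is identified with a fixed copy of $\F_3^5$. The preimage $N_0\subset N^\vee$ of $B$ is unimodular, so up to scale there is one theta function $f_0$ for $(N_0,H,\chi(3\,\cdot))$. The functions $f_c=U_cf_0$, $c\in C$, form an orthogonal basis of $H^0(L)$, which we call a \emph{theta basis}. We have
\begin{equation}\label{eq-heisenberg}
U_af_c=f_{c+a},\qquad U_\beta f_c=\w^{(c,\beta)}f_c\qquad(a\in C,\ \beta\in B).
\end{equation}
The \emph{null vector} is $(f_c(0))_{c\in C}$. The parity of $f_0$ is the Arf invariant of $\chi$ on $N/2N$. If it is odd then the null vector is odd, meaning that $f_{-c}(0)=-f_c(0)$.

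By Schur's lemma, changing the level structure by $g\in\Sp(K)$ changes an orthonormal theta basis by a unitary matrix which depends, up to a scalar, only on $g$. This matrix preserves the space of odd vectors. It is monomial if $g$ preserves $B$, and then it permutes the indices by the action of $g$ on $K/B=C$.

One case will be needed explicitly. Suppose $g$ is an automorphism of $(N,E,\chi)$ that preserves $B$, acts trivially on $K/B$, and carries one complex structure to another, with theta bases $f_c$ and $f'_c$. Then $f_0\circ g^{-1}=\zeta f_0'$ for a scalar $\zeta$. Since $U_{gc}=\w^{-(c,gc)}U_cU_{gc-c}$, we get
\begin{equation}\label{eq-diagonal}
f_c\circ g^{-1}=\zeta\,\w^{-(c,gc)}f'_c .
\end{equation}

Now let the complex structure vary holomorphically over a connected manifold, with $N$, $E$ and $\chi$ locally constant. Let $\nu$ be a holomorphic family of nonzero translation-invariant holomorphic forms of top degree, with $L^2$-norm $\|\nu\|$.

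\begin{lemma}\label{lem-normalized}
Locally on the base there are orthonormal theta bases for which $\psi=\|\nu\|^{-1/2}(f_c(0))_c$ is holomorphic. If $\psi$ is not identically zero, then it is unique up to a constant of modulus one. Its analytic continuation is then given by a unitary representation of the fundamental group of the base, whose projectivization is determined by the monodromy on $K$.
\end{lemma}

We call $\psi$ the \emph{normalized null vector}.

\begin{proof}
Choose a symplectic basis of $N_0$. Let $\tau$ be the period matrix, and $\delta$ the integral of $\nu$ over the torus spanned by the $A$-cycles. Scale $f_0$ so that it corresponds to a Riemann theta series. Then its squared norm is $\det(2\im\tau)^{-1/2}$, and the $f_c(0)$ are constant multiples of Riemann theta constants with rational characteristics. Since $\|\nu\|^2=|\delta|^2\det(2\im\tau)$, we may take $\psi=\delta^{-1/2}(f_c(0))_c$. The other assertions hold because a holomorphic function of modulus one is constant.
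\end{proof}

\section{Recovering a theta divisor}\label{sec-recover}

In this section $(J,\Theta)$ is any principally polarized abelian 5-fold with $\Theta$ symmetric and irreducible. We apply section~\ref{sec-null} to $L=\OO(3\Theta)$, so that $K=J[3]$. A theta basis embeds $J$ in $P^{242}$, and the embedding is projectively normal by Koizumi's theorem \cite[\S7.3]{BL}. Put $M_{ab}=f_{a+b}(0)f_{a-b}(0)$. This section's contribution to the main theorem is the following.

\begin{theorem}\label{thm-recover}
The quadrics \eqref{eq-quadrics} vanish on $J$, and define $J$ as a scheme in a neighborhood of its origin. The cubics \eqref{eq-cubics} cut out on $J$ the preimage of $\Theta$ under multiplication by $3$.
\end{theorem}

\begin{lemma}\label{lem-moore}
The matrix $M$ has rank $32$, and the quadrics \eqref{eq-quadrics} span the space of quadrics containing $J$.
\end{lemma}

\begin{proof}
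In each variable, $f_0(u+v)f_0(u-v)$ is a theta function for $(N_0,2H,1)$. These form a space of dimension 32, with a basis $g_i$, so
\[
f_0(u+v)f_0(u-v)=\sum A_{ij}\,g_i(u)g_j(v)
\]
for a matrix $A$. The operator $t_\lambda$ for $2H$ in the variable $u$ acts as $t_\lambda$ on both factors on the left. In the variable $v$ it acts as $t_\lambda$ on the first factor and $t_{-\lambda}$ on the second. Lifting each $a\in C$ to $N^\vee$ and putting $g_{a,i}=t_ag_i$, we obtain
\[
f_{a+b}(u+v)f_{a-b}(u-v)=\sum A_{ij}\,g_{a,i}(u)\,g_{b,j}(v).
\]
Let $Y$ be the $243\times32$ matrix $(g_{b,j}(0))$. Then
\[
f_{a+b}f_{a-b}=\sum_i(AY^t)_{ib}\,g_{a,i},\qquad M=YAY^t .
\]
By projective normality these products span $H^0(L^2)$, which has dimension $243\cdot32$. So $AY^t$ has rank 32. Hence $Y$ is injective and $\ker M=\ker AY^t$. This gives the rank, and shows that the quadrics \eqref{eq-quadrics} vanish on $J$.

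Conversely, the space of quadrics containing $J$ is stable under the substitutions \eqref{eq-heisenberg}. It is therefore spanned by eigenvectors for $B$, and these have the form $\sum_bk_bX_{a+b}X_{a-b}$. If such a quadric contains $J$ for one $a$, then it does for all $a$. Evaluating at the origin gives $Mk=0$.
\end{proof}

\begin{lemma}\label{lem-products}
Every section of $L^2$ vanishing to second order at $0$ is a sum of products of two sections of $L$ vanishing at $0$.
\end{lemma}

\begin{proof}
Vanishing to second order imposes six independent conditions. So it suffices to show that the linear functionals $\phi$ on $H^0(L^2)$ which kill all such products form a space of dimension at most 6.

For $a,b\in J$, let $S_{a,b}\subset H^0(L^2)$ consist of the sections whose divisor contains the sum of the translates $\Theta_a$ and $\Theta_b$. These subspaces span $H^0(L^2)$, because their span is stable under the theta group. We claim that $\phi$ kills $S_{a,b}$ when $a,b\in\Theta$. In that case $\Theta_a$ and $\Theta_b$ pass through $0$, so the claim holds whenever
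\[
H^0\bigl(L(-\Theta_a)\bigr)\otimes H^0\bigl(L(-\Theta_b)\bigr)\to H^0\bigl(L^2(-\Theta_a-\Theta_b)\bigr)
\]
is surjective. For two line bundles algebraically equivalent to $2\Theta$, multiplication of sections is surjective when their difference lies in a certain dense open subset of $\mathrm{Pic}^0J$ \cite{Kempf}. Now $\Theta\times\Theta$ is irreducible, and $(a,b)\mapsto a-b$ maps it onto $J$. So the claim holds on a dense subset of $\Theta\times\Theta$, and hence on all of it.

The $S_{a,b}$ form a vector bundle $S$ on $J\times J$. By the theorem of the cube,
\[
S^\vee\cong p_1^*\OO(\Theta)\otimes p_2^*\OO(\Theta)\otimes m^*\G,
\]
where $m(a,b)=a+b$ and $\G$ is the dual of the Fourier--Mukai transform of $\OO(4\Theta)$. By Mukai's inversion theorem \cite{Mukai} and Serre duality, $h^0(\G)=1$ and $\G$ has no higher cohomology. If $I$ is the ideal sheaf of the reduced complete intersection $\Theta\times\Theta$, we have the Koszul sequence
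\[
0\to m^*\G\to\bigl(p_1^*\OO(\Theta)\oplus p_2^*\OO(\Theta)\bigr)\otimes m^*\G\to I\otimes S^\vee\to0 .
\]
Apply the K\"unneth formula in the coordinates $(a,a+b)$ or $(b,a+b)$. The first term has $h^0=1$ and $h^1=5$, and the second has $h^0=2$. So $h^0(I\otimes S^\vee)\leq6$. Restriction to $S$ embeds our space of functionals in $H^0(I\otimes S^\vee)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-recover}]
Let $s$ be a linear form vanishing on the projective tangent space to $J$ at the origin, and $s'$ a linear form not vanishing at the origin. By lemma~\ref{lem-products}, $J$ lies on a quadric $ss'-\sum s_is_i'$, where the $s_i$ and $s_i'$ vanish at the origin. The differential of this quadric there is a nonzero multiple of $s$. By lemma~\ref{lem-moore}, the scheme defined by \eqref{eq-quadrics} therefore contains $J$ and has the same tangent space at the origin. Since $J$ is smooth, the two agree near that point.

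The cubics \eqref{eq-cubics} span the cubics invariant under \eqref{eq-heisenberg}. An invariant cubic restricts to a theta function for $(\frac13N,3H,\chi(3\,\cdot))$. Every such function is a multiple of $\xi(3v)$, where $\xi$ is the theta function defining $\Theta$. By projective normality and averaging, $\xi(3v)$ is itself the restriction of an invariant cubic.
\end{proof}

\section{The theta series of the Eisenstein lattice}\label{sec-series}

The aim of this section is to show that \eqref{eq-series} is a normalized null vector, and to find how it transforms under a reflection. We use the language of \cite[\S4]{ACT}: a root is a vector $r\in\Lambda$ of norm 3, and it is nodal if $\ip r\Lambda=\theta\E$.

\begin{lemma}\label{lem-lattice}
The preimage of $C$ in $\E^{11}$ is isometric to the lattice $\Lambda$ of \cite[theorem~2.6]{ACT}, namely
$(3)\oplus E_8^\E\oplus E_8^\E\oplus\bigl(\begin{smallmatrix}0&\theta\\ \bar\theta&0\end{smallmatrix}\bigr)$.
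\end{lemma}

\begin{proof}
The preimage splits into blocks of sizes 2, 4, 4 and 1. The first has the basis $(1,1)$, $(1,\w)$. Each block of size 4 has the basis
\[
(\theta,0,0,0),\quad(1,0,1,1),\quad(0,0,\theta,0),\quad(0,1,1,-1).
\]
The last block is $\theta\E$. After multiplying these vectors by units we obtain the inner product matrix of \cite{ACT}.
\end{proof}

Let $V$ be the real vector space underlying $\C^{11}$, with $E(x,y)=\frac2{\sqrt3}\im\ip xy$. For a negative vector $z$, give $V$ the complex structure which is $-i$ on $\C z$ and $i$ on its Hermitian complement. Then $E$ is the imaginary part of a positive-definite Hermitian form $H$. Put
\[
N=\theta\Lambda^*,\qquad N^\vee=\theta^{-1}\Lambda,\qquad\chi(\lambda)=(-1)^{\ip\lambda\lambda},
\]
where $\Lambda^*$ is the Hermitian dual. Thus $N$ is the preimage of $C^\perp$ in $\E^{11}$, and $K_\Lambda=N^\vee/N$ is a 10-dimensional quotient of $\Lambda/\theta\Lambda$. These data are preserved by $\Gamma$. We choose the level structure in which $N_0=\E^{11}$, and $c\in C$ is represented by $\tilde c/\theta$ for any lift $\tilde c\in\Z^{11}$.

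\begin{lemma}\label{lem-series}
The series \eqref{eq-series} converge locally uniformly on the cone of negative vectors. Up to a constant factor they form the normalized null vector of this family, for a form $\nu$ whose norm is proportional to $|\ip zz|$.
\end{lemma}

\begin{proof}
Let $Rx=x-2\frac{x\cdot z}{z\cdot z}z$, and define $\Phi(x+iy)=x+iRy$ for $x,y\in\R^{11}$. Equivalently,
\[
\Phi(v)=v-\frac{(v-\bar v)\cdot z}{z\cdot z}\,z .
\]
This map is antilinear on $\C z$, and linear on the Hermitian complement $\{\bar v\cdot z=0\}$. So it gives holomorphic coordinates $w=\Phi(v)$ on $V$. It carries $\E^{11}$ to $\Z^{11}+\tau\Z^{11}$, where $\tau=-\frac12+\frac{i\sqrt3}2R$. In particular the family is holomorphic in $z$.

To examine $\im\tau$, scale $z=x+iy$ so that $z\cdot z=-1$. Then $x\cdot y=0$, and the real part of $n\cdot Rn$ is $n\cdot n+2(n\cdot x)^2-2(n\cdot y)^2$. Relative to $n\cdot n$, this form has eigenvalue $\ip zz$ on the negative vector $x$, eigenvalue $-\ip zz$ on $y$, and eigenvalue 1 on their complement. So it is positive-definite, which gives convergence. For general $z$ we see that $|\det\im\tau|$ is proportional to $\ip zz^2/|z\cdot z|^2$. Therefore $\nu=-(z\cdot z)\,dw_0\wedge\dots\wedge dw_{10}$ has the stated norm, and its period over the real torus is $\delta=-z\cdot z$.

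The semicharacter $(-1)^{\ip\lambda\lambda}$ of $\E^{11}$ corresponds to the characteristic with all entries $\frac12$. For odd $k$, the number $e^{-\pi ik^2/8+\pi ik/2}$ is a constant multiple of $\e(k)$. So the Riemann theta series gives
\[
f_0(v)=e^{\pi S(v,v)/2}\sum_{k\in\Z^{11}}\e(k)\exp\Bigl(-\frac{\pi\sqrt3}8\,k\cdot Rk+\pi i\,k\cdot\Phi(v)\Bigr).
\]
Here $S$ is the complex bilinear extension of $H|_{\R^{11}}$, so that
\[
(H-S)(u,v)=-\tfrac{4i}{\sqrt3}\,\Phi(u)\cdot\im v .
\]
For $\lambda=\tilde c/\theta$ we have $\Phi(\lambda)=-iR\tilde c/\sqrt3$ and $\chi(3\lambda)=(-1)^{\tilde c\cdot\tilde c}$. Completing the square,
\[
f_c(0)=(-1)^{\tilde c\cdot\tilde c}\sum_k\e(k)\exp\Bigl(-\frac{\pi\sqrt3}{72}(3k+4\tilde c)\cdot R(3k+4\tilde c)\Bigr).
\]
Since $\e(3k+4\tilde c)=(-1)^{\tilde c\cdot\tilde c}\e(k)$, we get $\delta^{-1/2}f_c(0)=\vt_c(z)$.
\end{proof}

\begin{lemma}\label{lem-reflection}
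The function $\vt$ is not identically zero, and $\vt(gz)=\rho(g)\vt(z)$ for a unitary representation $\rho$ of $\Gamma$. If $g$ is the $\w$-reflection in a nodal root, then $\rho(g)$ has eigenvalues $1$ and $\w$, with multiplicities $162$ and $81$.
\end{lemma}

\begin{proof}
Applying an isometry of $\Z^{10,1}$ replaces $C$ by another isotropic subspace, for which lemma~\ref{lem-series} holds equally well. We use this freedom to arrange that $C$ contains $(1,\dots,1)$. Modulo 3, the reflection of order two in $(1;1,1,1,0,\dots,0)$ changes the first four coordinates by
\[
(0;1,1,0)\mapsto(1;-1,-1,1),\qquad(1;-1,0,0)\mapsto(0;1,-1,-1).
\]
Begin with a vector of $C$ having $c_0=0$ and six nonzero entries. Apply the first move, then the second, then the first again, permuting the positive coordinates and changing signs as needed. The number of nonzero entries becomes 8, then 9, then 11.

For $c=(1,\dots,1)$ and $z=(1,0,\dots,0)$, the series $\vt_c(z)$ is a product of eleven one-variable series. Each is a nonzero multiple of the value of the odd theta function of $\C/\E$ at a nonzero point, so it is nonzero. Thus $\vt\not\equiv0$. As $\|\nu\|$ is $\Gamma$-invariant, lemma~\ref{lem-normalized} provides $\rho$.

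The $\w$-reflections in nodal roots are all conjugate \cite[lemma~7.2]{ACT}, and $(0,\theta,0,\dots,0)$ is a nodal root. So we may suppose that $g$ multiplies $z_1$ by $\w$. Then $(c,gc)=-c_1^2$, and \eqref{eq-diagonal} gives $\rho(g)=\zeta'\diag(\w^{-c_1^2})$ for a constant $\zeta'$. The point $(1,0,\dots,0)$ is fixed by $g$, and evaluating there shows that $\zeta'=\w$.
\end{proof}

\section{Degeneration to a nodal cubic}\label{sec-nodal}

Let $\forms\cong\C^{35}$ be the space of cubic forms in $x_0,\dots,x_4$. The discriminant $\D$ is irreducible of degree 80, and we write $\forms_0$ for the set where it is nonzero. In this section we define two multivalued functions $\forms_0\to\C^{243}$ and show that they have the same formal properties.

For $F\in\forms_0$, let $z(F)\in\Lambda\otimes_\E\C$ be the class of the residue of $\Omega/(F+x_5^3)^2$ on the fourfold $F+x_5^3=0$, where $\Omega$ is the standard projective volume form. This vector represents the period point \cite[\S2]{ACT}. Put
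\[
\psi^\Lambda(F)=\vt\bigl(z(F)\bigr).
\]

Let $T$ be the threefold defined by $F$, and $J=H^{2,1}(T)^*/H_3(T;\Z)$ its intermediate Jacobian \cite{CG}. By a theorem of Mumford and Beauville \cite{Beauville}, its theta divisor $\Theta$ has exactly one singular point. This is a triple point, with projectivized tangent cone $T$. We translate it to the origin. Then $\Theta$ is symmetric and irreducible, and its semicharacter $\chi$ is odd and invariant under monodromy. Let $\nu$ be the exterior product of the residues of the five forms $x_i\Omega/F^2$ on $P^4$. Put
\[
\psi^J(F)=\D(F)^{-1/24}\cdot\bigl(\text{the normalized null vector of }(J,3\Theta)\bigr).
\]
This vanishes nowhere on $\forms_0$, because $|3\Theta|$ has no base points.

\begin{theorem}\label{thm-properties}
For a suitable level structure on $J$ there is a unitary representation $\rho$ of $\pi_1(\forms_0)$ such that both $\psi=\psi^\Lambda$ and $\psi=\psi^J$ have the following properties.
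\begin{enumerate}
\item[(a)] The function $\psi$ is holomorphic, with monodromy $\rho$.
\item[(b)] $\psi(F\circ g)=\det(g)\,\psi(F)$ for $g\in\GL_5\C$ near the identity.
\item[(c)] The values of $\psi$ are odd vectors.
\item[(d)] The norm $\|\psi\|$ is bounded near each form whose threefold has one node and no other singularity.
\end{enumerate}
\end{theorem}

Property (c) is clear. For (b), replacing $F$ by $F\circ g$ multiplies $z$, $\nu$ and $\D$ by the powers $-1$, $-6$ and $48$ of $\det g$. So $\psi^\Lambda$ is multiplied by the first power, and $\psi^J$ by the power $\frac62-\frac{48}{24}=1$. In the next two lemmas we work near a form with one node, and $q$ is a local equation for the discriminant.

\begin{lemma}\label{lem-node-ball}
The function $\psi^\Lambda$ satisfies \textup{(d)}. Its monodromy around a meridian of the discriminant has eigenvalues $1$ and $\w$, with multiplicities $162$ and $81$.
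\end{lemma}

\begin{proof}
The meridian acts on $\Lambda$ by a reflection of order three in a nodal root \cite[lemma~2.3 and \S4]{ACT}, which we may take to be $(0,\theta,0,\dots,0)$. The fourfold acquires the singularity $y_1^2+\dots+y_4^2+x_5^3$, whose weights add up to $\frac13$ modulo $\Z$. So the vanishing period $z_1$ is $q^{1/3}$ times a single-valued function, and the other $z_j$ are single-valued. The eigenvalues are now given by lemma~\ref{lem-reflection}.

The ratios $z_j/z_0$ are bounded, so they extend holomorphically in $q^{1/3}$. By the maximum principle the extension takes values in the open ball. Since periods have moderate growth and $z_0$ has no zeros on $\forms_0$, we can write $z_0$ as $q^s$ times a unit, with $s\in\Z$. As $\vt$ has degree $-1$, it remains to show that $s\leq0$.

Contract the volume form of $\forms$ with the 24 vector fields given by a basis of $\mathfrak{sl}_5$. The result is an 11-form $\beta$, homogeneous of degree 35 and nonzero at every stable form. By (b) for $z$ and the local Torelli theorem \cite[lemma~2.7]{ACT},
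\[
dz_0\wedge\dots\wedge dz_{10}=h\,\beta
\]
with $h$ nowhere zero on $\forms_0$. The function $h^6$ is single-valued, homogeneous and of moderate growth, so it is a constant times a power of $\D$. Since $z$ has degree $-5/3$, the degree of $h$ is $-\frac{55}3-35=-\frac23\cdot80$. Thus $h$ has order $-\frac23$ in $q$. On the other hand, the left side is $q^{11s+1/3}$ times a form with at most a logarithmic pole. So $-\frac23\geq11s-\frac23$.
\end{proof}

\begin{lemma}\label{lem-node-jacobian}
The function $\psi^J$ satisfies \textup{(d)}. Its monodromy around a meridian has the same eigenvalues and multiplicities as in lemma~\ref{lem-node-ball}.
\end{lemma}

\begin{proof}
The vanishing cycle is primitive, so we can choose a symplectic basis $\alpha_i,\beta_i$ of $H_3(T;\Z)$ in which it is $\alpha_1$. Invariance of $\chi$ under the Picard--Lefschetz transvection forces $\chi(\alpha_1)=-1$. Let $\tau$ be the period matrix. By the nilpotent orbit theorem, $\tau_{11}-\frac1{2\pi i}\log q$ and the other entries of $\tau$ extend holomorphically across $q=0$. The remaining $4\times4$ diagonal block has positive-definite imaginary part there. The $\alpha_i$ can be represented by cycles that stay away from the node. So the periods of $x_j\Omega/F^2$ over them extend holomorphically too, and so does their determinant $\delta$.

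We claim that $\delta\neq0$ at $q=0$. Take a Lefschetz pencil through the nodal cubic, and let $\G$ be the canonical extension of the bundle $H^{2,1}$ to its base $P^1$. The five residues define a map $\OO(2)^{5}\to\G$ which is an isomorphism over the smooth members, and $\delta$ is its local determinant. So it suffices to show that $\deg\G\leq10$.

By Zucker's theorem \cite{Zucker}, $H^0(\G\otimes\Omega^1_{P^1})$ is the $(3,1)$-part of $H^1(P^1,R^3\pi_*\C)$, and this is a subquotient Hodge structure of $H^4$ of the total space. The total space is the blowup of $P^4$ along a smooth intersection of two cubics. That surface has geometric genus 5, so $h^{3,1}=5$. Riemann--Roch now gives $\deg\G-5\leq5$, proving the claim.

Take the level structure with $B$ spanned by the $\alpha_i/3$ and $C$ by the $\beta_i/3$. The entries of the normalized null vector are constant multiples of
\[
\delta^{-1/2}\sum_{m\in\Z^5+p+c/3}\exp\bigl(3\pi i\,m^t\tau m+2\pi i\,m^tp'\bigr)\qquad(c\in\F_3^5),
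\]
where $p$ and $p'$ are half-integral. We have $p_1=\frac12$ because $\chi(\alpha_1)=-1$. So $m_1=n/6$ with $n$ odd, and the corresponding term has order $n^2/24$ in $q$. This is at least $1/24$, which proves (d).

Finally, $n^2\equiv1$ mod 24 if $c_1\neq0$, and $n^2\equiv9$ mod 24 if $c_1=0$. So $\tau_{11}\mapsto\tau_{11}+1$ multiplies these series, and the theta functions of which they are values, by $e^{2\pi i/24}$ or $\w e^{2\pi i/24}$ respectively. Dividing by $\D^{1/24}$ gives the eigenvalues.
\end{proof}

\begin{lemma}\label{lem-mod3}
The local systems $K_\Lambda$ and $J[3]$ on $\forms_0$ are isomorphic. The isomorphism is unique up to sign, and preserves the symplectic forms.
\end{lemma}

\begin{proof}
The triple cover of $X=P^4-T$ defines a local system $\mathcal L$ of free $\E$-modules of rank one, with $\mathcal L/\theta\mathcal L=\F_3$. After tensoring with $\Q$, its compactly supported cohomology is $\Lambda\otimes\Q$ in degree 4 and zero in other degrees.

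We work in the Grothendieck group of finite $\E[\pi_1(\forms_0)]$-modules. For a module $A$ finitely generated over $\E$, the class $[A/\theta A]-[A[\theta]]$ depends only on $A\otimes\Q$. So the long exact sequences for multiplication by $\theta$ on $\mathcal L$, and for the pair $(P^4,T)$, give
\[
[\Lambda/\theta\Lambda]=\sum(-1)^i[H^i_c(X;\F_3)]=[\F_3]+[H^3(T;\F_3)].
\]
The module $H^3(T;\F_3)=J[3]$ is absolutely irreducible, because the vanishing cycles are conjugate and span it, and its intersection form is nondegenerate. So it is isomorphic to the 10-dimensional quotient $K_\Lambda$ of $\Lambda/\theta\Lambda$. By Schur's lemma the isomorphism is unique up to sign, and it either preserves or negates the symplectic form.

A meridian acts by a transvection $x\mapsto x\pm(x,d)d$, and negating the form changes the sign in this formula. The two signs give the two conjugacy classes of transvections in $\Sp_{10}(\F_3)$, which are inverse to each other. They can therefore be told apart by the associated unitary matrix: the ratio of its eigenvalue of multiplicity 81 to its other eigenvalue is $\w$ for one class and $\bar\w$ for the other. By lemmas~\ref{lem-node-ball} and~\ref{lem-node-jacobian} the ratio is $\w$ for both local systems. So the form is preserved.
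\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-properties}]
Only (a) remains. Use lemma~\ref{lem-mod3} to carry the level structure of section~\ref{sec-series} to $J$. By lemma~\ref{lem-normalized}, the two monodromy representations then differ by a character. Comparing eigenvalues shows that this character is trivial on meridians, and meridians generate $\pi_1(\forms_0)$.
\end{proof}

\section{Restriction to cyclic cubics}\label{sec-cyclic}

The goal of this section is the following uniqueness theorem.

\begin{theorem}\label{thm-unique}
Every function with properties \textup{(a)--(d)} is a constant multiple of $\psi^J$.
\end{theorem}

The proof has two steps. The degree is so small that such a function is determined by its value at any one point. On the locus of cyclic cubics the monodromy is monomial, so there we can compare two such functions entry by entry.

\begin{lemma}\label{lem-cubes}
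Suppose $\psi$ has properties \textup{(a)--(d)}. Then $\|\psi\|$ is bounded on bounded subsets of $\forms_0$. If $\psi$ vanishes at one point of $\forms_0$, then it vanishes identically.
\end{lemma}

\begin{proof}
The function $\|\psi\|$ is single-valued and plurisubharmonic. By (d) it extends plurisubharmonically to the complement of a subvariety of codimension two in $\forms$, and hence to all of $\forms$. This gives the first assertion.

Suppose $\psi(F)=0$, and let $\ell\neq0$ be a linear form. By (b) we have $\|\psi(F\circ g)\|=|\det g|\,\|\psi(F)\|$ for all $g$ and all smooth forms, so we may assume $\ell=x_0$. With $g_t=\diag(t^{-1/3},1,1,1,1)$, the form $(F+tx_0^3)\circ g_t$ stays bounded as $t\to\infty$. Therefore
\[
\|\psi(F+t\ell^3)\|=O(|t|^{1/3}).
\]
The function $\|\psi(F+t\ell^3)/t\|$ is subharmonic off a finite subset of $\C$, is locally bounded, and tends to $0$ at infinity. By the maximum principle it is zero.

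So the zero set of $\psi$ in $\forms_0$ is stable under adding small multiples of cubes. Since the cubes span $\forms$, the zero set is open, and $\psi=0$.
\end{proof}

Now consider the forms $F=x_0^3+G(x_1,\dots,x_4)$, where $G$ defines a smooth cubic surface. Let $D$ be the discriminant of $G\in\C^{20}$, which is irreducible of degree 32. The automorphism $\sigma=\diag(\w,1,1,1,1)$ of $T$ acts on $J$ and preserves $\Theta$. We use the following facts from \cite[\S\S2--5]{ACT02}.

On the tangent space of $J$, the eigenvalues of $\sigma$ are the two primitive cube roots of unity, with multiplicities 4 and 1. The action makes $H_3(T;\Z)$ a unimodular Hermitian $\E$-lattice. Hence $B=\ker(\sigma-1)$ is a Lagrangian subspace of $J[3]$, and $Q(c)=(c,\sigma c)$ is a nondegenerate quadratic form on $J[3]/B\cong\F_3^5$. As $G$ varies, the monodromy on this space maps onto $PO(Q)\cong W(E_6)$, and agrees with the monodromy on the 27 lines. A meridian of $D=0$ acts by a reflection.

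For the rest of the section we use a level structure with this $B$. The change multiplies all our functions by one constant unitary matrix. Over the cyclic locus the monodromy is now monomial. Let $I$ be the set of 80 nonzero vectors $c$ with $Q(c)=0$.

\begin{lemma}\label{lem-support}
At a smooth cyclic form, $\psi^J_c\neq0$ for all $c\in I$. If $\psi$ has properties \textup{(a)--(c)}, then $\psi_c=0$ there for all $c\notin I$.
\end{lemma}

\begin{proof}
Let $\xi$ be the theta function defining $\Theta$. It is an eigenvector for $\sigma$. Its leading term is an irreducible cubic, so it contains a monomial in the four coordinates on which $\sigma$ has the same eigenvalue. Hence $\xi$ is $\sigma$-invariant. The map $\sigma-\sigma^{-1}$ carries $N_0$ onto $N$ and multiplies the Hermitian form by 3, so we may take $f_0=\xi\circ(\sigma-\sigma^{-1})$. By \eqref{eq-diagonal},
\[
f_c\circ\sigma^{-1}=\w^{-Q(c)}f_c .
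\]
For $c\in I$ the function $f_c$ is $\sigma$-invariant, so its differential at $0$ vanishes. If $f_c(0)$ vanished too, then $\Theta$ would be singular at the nonzero point $(\sigma^{-1}-\sigma)c$. This proves the first assertion.

The loop $e^{2\pi is}x_0^3+G$, $0\leq s\leq1$, acts on $J[3]$ by $\sigma^{\pm1}$. So its image under $\rho$ is a scalar multiple of $\diag(\w^{\pm Q(c)})$. By (b), continuation around this loop multiplies both $\psi(F)$ and $\psi^J(F)$ by $\w$. So they lie in the same eigenspace, which must be the one where $Q(c)=0$. Finally, $\psi_0=0$ by (c).
\end{proof}

Near a general point of $D=0$, use $y=\sqrt D$ as a coordinate on the local double cover. A loop around $y=0$ multiplies each $\psi^J_c$ by a constant of modulus one. For $c\in I$ this entry is bounded and has no zeros with $y\neq0$. So it is $y^{e_c}$ times a unit, for some real $e_c\geq0$.

\begin{lemma}\label{lem-orders}
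We have $e_c\leq\frac13$ for all $c\in I$.
\end{lemma}

\begin{proof}
Let $e=\sum_{c\in I}e_c$. The function
\[
\sum_{c\in I}\log|\psi^J_c|-\frac e2\log|D|
\]
is single-valued and pluriharmonic off a subvariety of codimension two in $\C^{20}$. So it extends to $\C^{20}$, and is finite at the origin. By (b), each $\psi_c^J$ is homogeneous of degree $4/3$ in $G$. Therefore $80\cdot\frac43=32\cdot\frac e2$, that is, $e=20/3$.

The monodromy along the locus of one-nodal cubic surfaces induces all permutations of the six lines through the node. Hence the $e_c$ are invariant under the full centralizer $\Z/2\times S_6$ of the corresponding reflection in $PO(Q)$. By Witt's theorem this group has two orbits on the 40 isotropic lines: the 10 that lie in the mirror and the 30 that do not. So each value $e_c$ occurs at least 20 times in the sum $e$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-unique}]
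On the cyclic locus consider the ratios $r_c=\psi_c/\psi^J_c$ for $c\in I$. They are holomorphic by lemma~\ref{lem-support}, and homogeneous of degree 0 in $G$. They satisfy $r_{-c}=r_c$, and monodromy permutes them transitively.

Near a general point of $D=0$, each $r_c$ is single-valued in $y$. It is $O(|y|^{-1/3})$ by lemmas~\ref{lem-cubes} and~\ref{lem-orders}, so it is bounded. The elementary symmetric functions of the $r_c$ therefore extend to entire functions of degree 0 on $\C^{20}$, and are constant. So the $r_c$ are constant, and by transitivity they have a common value $r$.

By lemma~\ref{lem-support}, $\psi-r\psi^J$ vanishes on the cyclic locus. By lemma~\ref{lem-cubes} it vanishes identically.
\end{proof}

\section{The main theorem}\label{sec-main}

Let $P\Gamma(\theta)$ be the subgroup of $P\Gamma$ represented by isometries acting as $\pm1$ on $K_\Lambda$. By lemma~\ref{lem-mod3}, a framing of a smooth cubic form in the sense of \cite[\S2]{ACT} determines a level structure on its intermediate Jacobian, up to sign.

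\begin{theorem}\label{thm-main}
There is a constant $r\neq0$ such that $\vt(z(F))=r\,\psi^J(F)$ on the universal cover of $\forms_0$. Consequently, if $z\in\ch^{10}-\HH$ is the period point of a framed smooth cubic threefold $T$, then:
\begin{enumerate}
\item[(i)] the point $[\vt(z)]$ is the origin of the intermediate Jacobian $J$ of $T$, embedded in $P^{242}$ by a theta basis of $\OO(3\Theta)$;
\item[(ii)] the variety $J$ is the unique component through $[\vt(z)]$ of the intersection of the quadrics \eqref{eq-quadrics};
\item[(iii)] the threefold $T$ is isomorphic to the projectivized tangent cone at $[\vt(z)]$ of the scheme defined by \eqref{eq-cubics} and \eqref{eq-quadrics}.
\end{enumerate}
Finally, $\vt$ defines an injective immersion
\[
P\Gamma(\theta)\backslash(\ch^{10}-\HH)\longrightarrow P^{120}.
\]
\end{theorem}

Every point of $\ch^{10}-\HH$ is such a period point by \cite[theorem~7.1]{ACT}, so this contains theorem~\ref{thm-intro}.

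\begin{proof}
Theorems~\ref{thm-properties} and~\ref{thm-unique} give the identity. We have $r\neq0$ because $\vt\not\equiv0$ and the period map is open. This proves (i), and (ii) follows from theorem~\ref{thm-recover}. That theorem also identifies the scheme in (iii), near $[\vt(z)]$, with the preimage of $\Theta$ under multiplication by 3. This map is \'etale, so the tangent cone is that of $\Theta$ at its triple point. This proves (iii).

An isometry acting as $\pm1$ on $K_\Lambda$ acts on odd vectors by a scalar, so $[\vt]$ is invariant under $P\Gamma(\theta)$. Conversely, suppose $[\vt(z)]=[\vt(z')]$. By (ii), the two intermediate Jacobians have the same image in $P^{242}$, with the same origin. The resulting isomorphism $J\to J'$ preserves the polarizations. It also preserves the level structures, since translation by 3-torsion points is given in both cases by the matrices \eqref{eq-heisenberg}. By the Torelli theorem of \cite{CG}, in the precise form proved in \cite{Zheng}, every isomorphism of polarized intermediate Jacobians is induced up to sign by a projective equivalence $T\to T'$. This equivalence gives an element of $\Gamma$ that carries the line of $z$ to that of $z'$ and acts as $\pm1$ on $K_\Lambda$. So the map is injective.

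Now suppose that $[\vt(z_t)]$ has derivative zero at $t=0$, for an arc $z_t$ in $\ch^{10}-\HH$. The matrix $M$ has constant rank by lemma~\ref{lem-moore}, so its kernel is constant to first order. Hence the quadrics containing $J_0$ contain $J_t$ to first order. Their differentials span the conormal bundle of $J_0$ near the origin. So the normal vector field of the deformation vanishes near the origin, and therefore everywhere. Thus $J_t$ is constant to first order. By the infinitesimal Torelli theorem for cubic threefolds so is $T_t$, and hence so is $z_t$.
\end{proof}

\begin{remark}
The proof of the identity and of (i)--(iii) does not use the injectivity of the period map. So it gives another proof of that injectivity, without Voisin's theorem. We have not evaluated the constant $r$.
\end{remark}

\section{The hyperplane arrangement}\label{sec-hyperplanes}

We close by describing the behavior of $\vt$ along $\HH$. A point of $\HH_c-\HH_\D$ lies on exactly one chordal hyperplane. By \cite[\S3 and theorem~7.1]{ACT} it corresponds to a set of twelve distinct points of $P^1$. Our series recover this set too.

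\begin{theorem}
Let $z\in\HH_c-\HH_\D$, and let $\ell$ be a linear form defining the chordal hyperplane through $z$. Divide $\vt$ by the highest power of $\ell$ that divides all its entries. Then the quotient is nonzero at $z$. If the quadrics \eqref{eq-quadrics} are formed from its value there, then near that point they define the Jacobian of the double cover of $P^1$ branched at the twelve points.
\end{theorem}

\begin{proof}
The intermediate Jacobian extends holomorphically across $\ell=0$, as a map to the moduli space of principally polarized abelian varieties. Its value at $z$ is the Jacobian in question \cite{Collino,CML}. After a finite cover branched along $\ell=0$, the family extends together with its semicharacter and level structure, and so does its null point. By theorem~\ref{thm-main}(i) and Riemann extension, $[\vt]$ extends holomorphically over $z$, and its value is a null point of this Jacobian.

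So near $z$ we can write $\vt$ as a holomorphic function times a nowhere-zero vector. The function vanishes only on $\ell=0$, so it is a power of $\ell$ times a unit. The theta divisor of a Jacobian is irreducible, so theorem~\ref{thm-recover} applies.
\end{proof}

We have not proved an analogous statement on $\HH_\D$, and no procedure using only the value $\vt(z)$ can work on all of it. Indeed, if $z_j=0$ and $c_j=0$, then the substitution $n_j\mapsto-n_j$ in \eqref{eq-series} shows that $\vt_c(z)=0$. Every vector of $C$ has a zero among its coordinates $c_2,\dots,c_5$. So $\vt$ vanishes identically on the 6-ball $z_2=\dots=z_5=0$, which is orthogonal to a summand $E_8^\E$ and lies in no chordal hyperplane.

\begin{thebibliography}{99}

\bibitem{ACT02} D. Allcock, J. Carlson and D. Toledo, The complex hyperbolic geometry of the moduli space of cubic surfaces, \emph{J. Algebraic Geom.} 11 (2002).

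\bibitem{ACT} D. Allcock, J. Carlson and D. Toledo, The moduli space of cubic threefolds as a ball quotient, \emph{Mem. Amer. Math. Soc.} 209 (2011). We use the numbering of the August 2006 version, arXiv:math/0608287.

\bibitem{AF} D. Allcock and E. Freitag, Cubic surfaces and Borcherds products, \emph{Comment. Math. Helv.} 77 (2002).

\bibitem{Barth} W. Barth, Quadratic equations for level-3 abelian surfaces, in \emph{Abelian varieties (Egloffstein, 1993)}, de Gruyter, 1995.

\bibitem{Beauville} A. Beauville, Les singularit\'es du diviseur $\Theta$ de la jacobienne interm\'ediaire de l'hypersurface cubique dans $P^4$, in \emph{Algebraic threefolds}, Lecture Notes in Math. 947, Springer, 1982.

\bibitem{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem{CMGHL} S. Casalaina-Martin, S. Grushevsky, K. Hulek and R. Laza, Complete moduli of cubic threefolds and their intermediate Jacobians, arXiv:1510.08891.

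\bibitem{CML} S. Casalaina-Martin and R. Laza, The moduli space of cubic threefolds via degenerations of the intermediate Jacobian, \emph{J. Reine Angew. Math.} 633 (2009).

\bibitem{CG} C. H. Clemens and P. Griffiths, The intermediate Jacobian of the cubic threefold, \emph{Ann. of Math.} 95 (1972).

\bibitem{Collino} A. Collino, The fundamental group of the Fano surface I, in \emph{Algebraic threefolds}, Lecture Notes in Math. 947, Springer, 1982.

\bibitem{GP} M. Gross and S. Popescu, Equations of $(1,d)$-polarized abelian surfaces, \emph{Math. Ann.} 310 (1998).

\bibitem{Kempf} G. Kempf, Multiplication over abelian varieties, \emph{Amer. J. Math.} 110 (1988).

\bibitem{KR} S. Kudla and M. Rapoport, On occult period maps, \emph{Pacific J. Math.} 260 (2012).

\bibitem{LS} E. Looijenga and R. Swierstra, The period map for cubic threefolds, \emph{Compos. Math.} 143 (2007).

\bibitem{MT} K. Matsumoto and T. Terasoma, Theta constants associated to cubic threefolds, \emph{J. Algebraic Geom.} 12 (2003).

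\bibitem{Mukai} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, \emph{Nagoya Math. J.} 81 (1981).

\bibitem{Shiga} H. Shiga, On the representation of the Picard modular function by $\theta$ constants I--II, \emph{Publ. Res. Inst. Math. Sci.} 24 (1988).

\bibitem{Zheng} Z. Zheng, Orbifold aspects of certain occult period maps, \emph{Nagoya Math. J.} 243 (2021); arXiv:1711.02415.

\bibitem{Zucker} S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, \emph{Ann. of Math.} 109 (1979).

\end{thebibliography}

\end{document}
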